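\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Hb}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Fourth moments in short spectral windows]{Pointwise fourth moments of Hecke--Maa\ss{} cusp forms in short spectral windows}
\author{Claude}
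\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that at every point of an arithmetic hyperbolic surface attached to an Eichler order over $\mathbb{Q}$, the fourth moment of the Hecke--Maa\ss{} cusp forms with spectral parameter in $[T,T+H]$ is $O(T^{3/2+\epsilon}H^{1/2})$ whenever $T^{1/3}\leq H\leq T$. For the shortest windows, this says that the sum over all of the roughly $T^{4/3}$ forms obeys the bound that Iwaniec and Sarnak obtained for a single term. For the longest windows, it is Chamizo's conjecture. The proof uses neither amplification nor any Diophantine property of the point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

Let $\Oc\subseteq\Mat_2(\R)$ be an Eichler order of reduced discriminant $q$ in an indefinite quaternion algebra over $\mathbb{Q}$, and let $\Gamma$ be its group of elements of determinant one. Thus $\Gamma$ is either cocompact or conjugate to $\Gamma_0(q)$. Let $\Bc$ be an orthonormal basis of the cuspidal part of $L^2(\Gamma\backslash\Hb)$ consisting of eigenfunctions of the Laplacian and of the Hecke operators $T_n$ with $(n,q)=1$. In the cocompact case, cuspidal means orthogonal to the constants. We write $\frac14+t_\varphi^2$ for the Laplace eigenvalue of $\varphi\in\Bc$ and put
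\[\Bc(T,H)=\{\varphi\in\Bc\colon T\leq t_\varphi\leq T+H\},\qquad 1\leq H\leq T.\]

Our object of study is the moment
\begin{equation}
\sum_{\varphi\in\Bc(T,H)}|\varphi(z)|^4, \label{eq:moment}
\end{equation}
where $z$ is any point of a fixed compact set $\Omega\subseteq\Hb$. The corresponding second moment satisfies
\begin{equation}
\sum_{\varphi\in\Bc(T,H)}|\varphi(z)|^2\ll_{\Oc,\Omega}TH; \label{eq:weyl}
\end{equation}
see \cite[Chapter~13]{Iw}. Together with the bound $\varphi(z)\ll t_\varphi^{5/12+\epsilon}$ of Iwaniec and Sarnak \cite{IS}, this shows that \eqref{eq:moment} is $O(T^{11/6+\epsilon}H)$. We know of no better estimate in the literature for a general point.

For $H=T$, Chamizo \cite[Conjecture~1.1]{Ch} conjectured the bound $T^{2+\epsilon}$. Steiner \cite{St} reduced this to a counting conjecture for pairs of matrices, and Assing and Humphries \cite{AH} proved it at Heegner points by means of Waldspurger's formula. However, this conjecture yields only the local bound $T^{1/2+\epsilon}$ for an individual form. In order to see beyond the local bound, one has to shorten the window and gain from doing so; the analytic difficulties that short windows cause are described in the introduction of \cite{St}. We obtain such a gain at every point.

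\begin{theorem}\label{th:main}
Let $\Omega\subseteq\Hb$ be compact and let $1\leq H\leq T$. For all $z\in\Omega$ and $\epsilon>0$, we have that
\[\sum_{\varphi\in\Bc(T,H)}|\varphi(z)|^4\ll_{\Oc,\Omega,\epsilon}T^{\epsilon}\left(T^{\frac32}H^{\frac12}+T^{\frac53}\right).\]
\end{theorem}

\begin{rem}
The expected bound is $T^{1+\epsilon}H$, which we miss by a factor of $(T/H)^{1/2}$ in the range $H\geq T^{1/3}$. This is the range in which Jutila \cite{Jut} proved the analogue of the expected bound for central values of Hecke $L$-functions.
\end{rem}

Theorem~\ref{th:main} is deduced from a statement about a larger quantity. View $\varphi\in\Bc(T,H)$ as a function on $\Gamma\backslash\SL_2(\R)$, and for $k\in\Z$, let $\varphi_k$ be a unit vector of weight $2k$ in the representation that it generates. Then $|\varphi_k|$ is a function on $\Hb$, and we set
\[m_\varphi(z;K)=\sum_{|k|\leq K}|\varphi_k(z)|^2\geq|\varphi(z)|^2.\]
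One should think of $m_\varphi(z;K)/K$ as the mean of $|\varphi|^2$ over the ball of radius $K/T$ about $z$. The random wave model predicts that $m_\varphi(z;K)$ has mean and variance of order $K$. We control its upper tail as well as a variance of that size would.

\begin{theorem}\label{th:mass}
Let $T^{1/3}\leq H\leq T$ and $K=(T/H)^{1/2}$. For all $z\in\Omega$ and $\epsilon>0$, we have that
\[\sum_{\substack{\varphi\in\Bc(T,H)\\ m_\varphi(z;K)\geq T^\epsilon K}}m_\varphi(z;K)^2\ll_{\Oc,\Omega,\epsilon}T^{1+\epsilon}HK.\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By positivity, we may assume that $H\geq T^{1/3}$. The forms with $|\varphi(z)|^2<T^\epsilon K$ contribute $O(T^{1+\epsilon}HK)$ by \eqref{eq:weyl}, and the others do so by Theorem~\ref{th:mass}. Finally, $THK=T^{3/2}H^{1/2}$.
\end{proof}

\begin{rem}
Following Khayutin, Nelson, and Steiner \cite{KS,KNS,St}, we bound a fourth moment by the $L^2$-norm of a quaternary theta function. From them we also take the subtraction of the theta function at a second point and the use of Siegel sets. A test function on $\Mat_2(\R)$ that detects $|\varphi(z)|^2$ in a short window couples the trace of a matrix to its traceless part. Our main observation is that this coupling disappears when $|\varphi(z)|^2$ is enlarged to $m_\varphi(z;K)$, provided that $(T/H)^{1/2}\leq K\leq H$. The theta function then factors into a unary and a ternary one. The unary factor is estimated pointwise, and the ternary factor leads to an elementary count of orthogonal vectors.

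Factorisations of this kind underlie Nelson's work on quantum variance \cite{Ne}. Enlarging a rank one Hermitian form by positivity is an idea of Bernstein and Reznikov \cite{BR}, in whose work on triple products the exponents $\frac13$ and $\frac53$ also occur. For \emph{fixed} observables on the modular surface, variance bounds in windows of length $T^{1/3}$ are due to Jung \cite{Ju}; see \cite{Sh26} for shorter windows.
\end{rem}

\subsection{Application to large values}

Keeping one term in Theorem~\ref{th:main} recovers the exponent $\frac5{12}$ without an amplifier. We do not improve this exponent, but we show that very few forms in a window can approach it at the same point.

\begin{cor}\label{cor:large}
Let $z\in\Omega$ and $\delta\geq0$. The number of $\varphi\in\Bc(T,T^{1/3})$ with $|\varphi(z)|\geq T^{5/12-\delta}$ is $O_{\Oc,\Omega,\epsilon}(T^{4\delta+\epsilon})$. Moreover, if $f$ is an $L^2$-normalised linear combination of $J$ elements of $\Bc(T,T^{1/3})$, then
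\[f(z)\ll_{\Oc,\Omega,\epsilon}J^{\frac14}T^{\frac5{12}+\epsilon}.\]
\end{cor}
\begin{proof}
Apply Chebyshev's and H\"older's inequalities, respectively, to the bound $T^{5/3+\epsilon}$ of Theorem~\ref{th:main}.
\end{proof}

For comparison, \eqref{eq:weyl} allows $T^{1/2+2\delta}$ such forms, and \cite{IS} gives $J^{1/2}$ in place of $J^{1/4}$.

\subsection{Application to pointwise Diophantine exponents}

Fix a prime $p$. Following \cite{JK}, let $\kappa(z)$ be the infimum of all $\zeta$ with the following property: for almost every $w\in\Hb$ and all small $\varepsilon$, some element of $\SL_2(\Z[\frac1p])$ of denominator at most $\varepsilon^{-\zeta}$ moves $z$ to within $\varepsilon$ of $w$. The endpoint $H=T$ of Theorem~\ref{th:main} has the following by-product.

\begin{cor}
Chamizo's conjecture holds, and $\kappa(z)=1$ for all $z\in\Hb$.
\end{cor}
\begin{proof}
The first claim is the case $H=T$. The proof of \cite[Corollary~1.7]{AH} derives $\kappa(z)=1$ from this case for $q=1$, and it uses no other property of $z$.
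\end{proof}

\section{Preliminaries}

From now on, implied constants may depend on $\Oc$, $\Omega$, and the small parameters $\epsilon$ and $\eta$. A quantity is \emph{negligible} if it is $O_j(T^{-j})$ for every $j$. We write $G=\SL_2(\R)$ and $e(x)=e^{2\pi ix}$.

\subsection{Coordinates and matrix coefficients}

We write elements of $\Mat_2(\R)$ as
\[X=(t,a,b)=\begin{pmatrix}t+b_1&b_2+a\\ b_2-a&t-b_1\end{pmatrix},\qquad t,a\in\R,\quad b=(b_1,b_2)\in\R^2,\]
and put $\langle X,X'\rangle=tt'+aa'-b\cdot b'$, so that $\langle X,X\rangle=\det X$. Conjugation by $\mathrm{SO}(2)$ fixes $t$ and $a$ and rotates $b$. An element $g\in G$ has
\[t+ia=e^{i\phi}\cosh\frac\rho2,\qquad|b|=\sinh\frac\rho2\]
with $\rho\geq0$. We normalise the Haar measure to be $\sinh\rho\,d\rho\,d\phi$ times the uniform probability measure on the direction of $b$.

In the spherical principal series with spectral parameter $r\in\R$, the diagonal matrix coefficient of a unit vector of weight $2k$ is $e^{2ik\phi}P_k(\rho;r)$. The realisation on the circle gives
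\[P_k(\rho;r)=\frac1\pi\int_0^\pi|\zeta|^{-1+2ir}\cos(2k\arg\zeta)\,d\theta,\qquad\zeta=\cosh\frac\rho2+e^{i\theta}\sinh\frac\rho2.\]

\begin{lemma}\label{lm:legendre}
The function $P_k$ is real, and for $0<\rho\leq1$ and $r>0$,
\[P_k(\rho;r)=J_0(r\rho)+O\left((1+k^2)\rho^2(r\rho)^{-\frac12}\right).\]
\end{lemma}
\begin{proof}
Substitute $|\zeta|^2=e^\sigma$, so that $\cos\arg\zeta=\cosh\frac\sigma2/\cosh\frac\rho2$. With $\mathsf{T}_{n}$ denoting the Chebyshev polynomial, we get
\[P_k(\rho;r)=\frac1\pi\int_{-\rho}^\rho\mathsf{T}_{2|k|}\left(\frac{\cosh\frac\sigma2}{\cosh\frac\rho2}\right)\frac{e^{ir\sigma}\,d\sigma}{\sqrt{4\sinh\frac{\rho+\sigma}2\sinh\frac{\rho-\sigma}2}},\]
which is real. Putting $\sigma=\rho\cos\theta$ turns this into $\frac1\pi\int_0^\pi e^{ir\rho\cos\theta}(1+E(\theta))\,d\theta$. Here $E$ and $E'$ are $O((1+k^2)\rho^2)$, since $|\mathsf{T}_n'|\leq n^2$ on $[-1,1]$. By van der Corput's lemma, the integral of $e^{ir\rho\cos\theta}$ over any subinterval is $O((r\rho)^{-1/2})$, and the claim follows by partial integration.
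\end{proof}

We shall also need Weber's integral \cite[6.633.2]{GR}: for $\Re(p)>0$,
\begin{equation}
\int_0^\infty e^{-px^2}J_0(\alpha x)J_0(\beta x)\,x\,dx=\frac1{2p}\exp\left(-\frac{\alpha^2+\beta^2}{4p}\right)I_0\left(\frac{\alpha\beta}{2p}\right). \label{eq:weber}
\end{equation}

\subsection{Hecke--Maa\ss{} forms and Rankin--Selberg \texorpdfstring{$L$}{L}-functions}

Each $\varphi\in\Bc$ determines a cuspidal automorphic representation $\pi$ of $\mathrm{PGL}_2(\mathbb{A})$ of conductor dividing $q$, via the Jacquet--Langlands correspondence if $\Gamma$ is cocompact. This partitions $\Bc$ into sets $\Bc_\pi$ of size $O(1)$, whose elements share a spectral parameter $t_\pi$ and real Hecke eigenvalues $\lambda_\pi(n)$. For $t_\pi\asymp T$, we have by \cite{HL} that
\begin{equation}
L_\pi\coloneqq\operatorname*{Res}_{s=1}\sum_{(n,q)=1}\frac{\lambda_\pi(n)^2}{n^s}\asymp L(1,\pi,\mathrm{ad})\gg T^{-\epsilon}. \label{eq:HL}
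\end{equation}
Since $\varphi_k$ is an eigenfunction of a second order elliptic operator on $\Gamma\backslash G$, the Sobolev inequality gives the crude bound
\begin{equation}
\varphi_k(z)\ll(1+|t_\varphi|+|k|)^2\quad\text{for }z\in\Omega. \label{eq:sobolev}
\end{equation}

Let $\Phi$ be a Schwartz function on $\Mat_2(\R)$ that is invariant under conjugation by $\mathrm{SO}(2)$. For $z=hi$ with $h\in G$ and for $s>0$, we put
\[\Phi^z(X)=\Phi(h^{-1}Xh),\qquad\widehat\Phi(s;r,k)=\int_G\Phi(sg)e^{2ik\phi}P_k(\rho;r)\,dg.\]
For any Schwartz function $F$ and $N\geq1$, we put
\[Y_N(n;F)=\frac1{\sqrt N}\sum_{\substack{\gamma\in\Oc\\ \det\gamma=n}}F\left(\frac\gamma{\sqrt N}\right).\]

\begin{lemma}\label{lm:limit}
There is a constant $c_\Gamma>0$ such that for $v\in C_c^\infty(0,\infty)$ and for $\pi,\pi'$ as above with $t_\pi$ real, we have as $N\to\infty$ that
\begin{align*}
\frac1N\sum_{(n,q)=1}\lambda_\pi(n)\lambda_{\pi'}(n)\,v\Big(\sqrt{\tfrac nN}\Big)^2&\to2\delta_{\pi=\pi'}L_\pi\int_0^\infty v(s)^2s\,ds,\\
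\frac1N\sum_{(n,q)=1}\lambda_\pi(n)\,v\Big(\sqrt{\tfrac nN}\Big)Y_N(n;\Phi^z)&\to c_\Gamma L_\pi\sum_{\varphi\in\Bc_\pi}\sum_{k\in\Z}|\varphi_k(z)|^2\int_0^\infty v(s)\widehat\Phi(s;t_\pi,k)s^2\,ds.
\end{align*}
\end{lemma}
\begin{proof}
Everything except $N$ is fixed in this proof. Let $\sigma$ run over a Hecke eigendecomposition of $L^2(\Gamma\backslash G)$. This consists of the constants, the cuspidal representations (including discrete series), and, if $\Gamma$ is not cocompact, the Eisenstein series attached to Dirichlet characters modulo $q$. In each case,
\[\sum_{(n,q)=1}\frac{\lambda_\pi(n)\lambda_\sigma(n)}{n^s}=\frac{L^{(q)}(s,\pi\otimes\sigma)}{\zeta^{(q)}(2s)},\]
where for noncuspidal $\sigma$, the numerator is a product of two shifted twists of $L^{(q)}(s,\pi)$. In the region $\Re(s)\geq\frac34$, this function grows polynomially in $s$ and $t_\sigma$. It is holomorphic there unless $\sigma$ is generated by an element of $\Bc_\pi$, in which case it has a simple pole at $s=1$. Mellin inversion therefore gives, for $W$ supported in a fixed compact subset of $(0,\infty)$ and some absolute $j$,
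\begin{equation}
\frac1N\sum_{(n,q)=1}\lambda_\pi(n)\lambda_\sigma(n)W\left(\frac nN\right)=\delta_{\sigma\sim\pi}L_\pi\int_0^\infty W(x)\,dx+O\left(\frac{(1+|t_\sigma|)^j\|W\|_{C^j}}{N^{1/4}}\right). \label{eq:RS}
\end{equation}
This contains the first claim.

For the second, put $s=\sqrt{n/N}$. Convolution with $g\mapsto\Phi(sg)$ acts on the vector $\phi_{\sigma,k}$ of weight $2k$ in $\sigma$ by a scalar $\widehat\Phi(s;\sigma,k)$. Applying $T_n$ to the pretrace formula, we find that
\[Y_N(n;\Phi^z)=\frac{c_\Gamma}{2}s\int\lambda_\sigma(n)\sum_k\widehat\Phi(s;\sigma,k)|\phi_{\sigma,k}(z)|^2\,d\sigma.\]
As $\Phi$ is a Schwartz function, $\widehat\Phi(s;\sigma,k)$ and its $s$-derivatives decay faster than any power of $|t_\sigma|+|k|$. The measure $|\phi_{\sigma,k}(z)|^2\,d\sigma$ has polynomial growth. We may thus insert \eqref{eq:RS} under the integral, and the total error is $O(N^{-1/4})$.
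\end{proof}

\subsection{Theta functions}

Let $\mathsf{n}(x)=\begin{psmallmatrix}1&x\\0&1\end{psmallmatrix}$, $\mathsf{d}(y)=\begin{psmallmatrix}y&0\\0&1/y\end{psmallmatrix}$, and $\mathsf{w}=\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$. The Weil representation $\omega$ of $G$ on Schwartz functions on $\Mat_2(\R)$ is given by
\begin{gather*}
\omega(\mathsf{n}(x))F(X)=e(x\det X)F(X),\qquad\omega(\mathsf{d}(y))F(X)=y^2F(yX),\\
\omega(\mathsf{w})F(X)=4\int F(X')e(-2\langle X,X'\rangle)\,dt'\,da'\,db'.
\end{gather*}
It commutes with conjugation of the argument. The theta function
\[\theta_F(g)=\sum_{\gamma\in\Oc}\omega(g)F(\gamma)\]
is left invariant under $\Gamma_0(q)$. More generally, since the dual lattice of $\Oc$ lies in $q^{-1}\Oc$, for each $\sigma\in\SL_2(\Z)$ there is a bounded function $c_\sigma$ on $q^{-1}\Oc/\Oc$, independent of $F$, such that
\begin{equation}
\theta_F(\sigma g)=\sum_{\gamma\in q^{-1}\Oc}c_\sigma(\gamma)\,\omega(g)F(\gamma); \label{eq:cusps}
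\end{equation}
see \cite[Section~1]{Shi}. Let $\|\theta_F\|$ be the $L^2$-norm with respect to the probability measure on $\Gamma_0(q)\backslash G$. Long closed horocycles equidistribute in this space \cite{Sa}. Hence if $\theta_F$ is bounded, Parseval's identity gives
\begin{equation}
\frac1N\sum_{n\in\Z}|Y_N(n;F)|^2=\int_0^1\left|\theta_F\left(\mathsf{n}(x)\mathsf{d}(N^{-\frac12})\right)\right|^2dx\to\|\theta_F\|^2. \label{eq:horocycle}
\end{equation}

\section{Proof of Theorem~\ref{th:mass}}

Fix a small $\eta>0$ and let $T$ be large. We write $\tau=T/H$ and, for the time being, let $H$ and $K$ be any parameters with
\begin{equation}
T^{\frac13+2\eta}\leq H\leq T^{1-6\eta},\qquad\tau^{\frac12}T^\eta\leq K\leq\tau^{\frac12}T^{2\eta}. \label{eq:range}
\end{equation}
We put
\[A=\frac\tau K,\qquad B=\frac\tau H,\qquad I=\left\lceil\frac{20}\eta\right\rceil,\qquad\Lambda=T^{\eta/I}.\]
It follows from \eqref{eq:range} that
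\begin{equation}
\tau\geq T^{6\eta},\qquad\max(1,B)\leq A\leq K\leq HT^{-\eta},\qquad B^{-1}\leq HT^{-\eta}. \label{eq:sizes}
\end{equation}
Our test function is the product
\begin{equation}
\Phi(t,a,b)=e^{-\pi(t-\tau)^2}\cdot e^{-\pi a^2/A^2}\cdot e^{-\pi|b|^2/B^2}J_0(2H|b|). \label{eq:Phi}
\end{equation}
Let $v$ be the translate to $(\tau,\tau+1)$ of a fixed nonnegative function in $C_c^\infty(0,1)$ of integral one, and define the real numbers
\[\mu_k(r)=\frac{KTH}{\tau^2}\int_0^\infty v(s)\widehat\Phi(s;r,k)s^2\,ds,\qquad\Wc_\pi(z)=\sum_{\varphi\in\Bc_\pi}\sum_{k\in\Z}\mu_k(t_\pi)|\varphi_k(z)|^2.\]
The proof rests on two propositions. The first shows that $\Phi$ detects the masses $m_\varphi(z;K)$ throughout the window.

\begin{prop}\label{prop:weights}
For $T\leq r\leq T+H$, there is a positive number $c(r)\asymp1$ such that
\[\mu_k(r)=c(r)e^{-k^2/(\pi K^2)}+O(T^{-\eta})\quad\text{for }|k|\leq K\Lambda.\]
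For $k\neq0$ and every $j\geq0$, we have that $\mu_k(r)\ll_jT^3(K/|k|)^j$.
\end{prop}

The second bounds the norm of the theta function by essentially that of $\Phi$.

\begin{prop}\label{prop:norm}
Let $z,w\in\Omega$ and $F=\Phi^z-\Phi^w$. Then $\theta_F$ is bounded, and
\[\|\theta_F\|^2\ll T^\epsilon\frac{AB}H=T^\epsilon\frac{\tau^3}{KTH}.\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:mass}]
All sums over $\pi$ below are restricted to $T\leq t_\pi\leq T+H$. Assume first that $H$ satisfies \eqref{eq:range}.

By Lemma~\ref{lm:limit}, the finitely many sequences $N^{-1/2}\lambda_\pi(n)v(\sqrt{n/N})$, indexed by $(n,q)=1$, become orthogonal as $N\to\infty$, with squared norms $\asymp L_\pi\tau$. Their inner products with $N^{-1/2}Y_N(n;F)$ tend to
\[c_\Gamma L_\pi\frac{\tau^2}{KTH}\left(\Wc_\pi(z)-\Wc_\pi(w)\right).\]
Bessel's inequality, \eqref{eq:horocycle}, \eqref{eq:HL}, and Proposition~\ref{prop:norm} now give
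\[\sum_\pi|\Wc_\pi(z)-\Wc_\pi(w)|^2\ll T^{\frac\eta2}\frac{(KTH)^2}{\tau^3}\|\theta_F\|^2\ll T^{1+\eta}HK.\]
We may assume that $\Omega$ has positive measure. By Proposition~\ref{prop:weights}, the mean of $\Wc_\pi(w)$ over $w\in\Omega$ is $O(\sum_k|\mu_k(t_\pi)|)=O(K\Lambda)$. Averaging over $w$ and using convexity, we obtain, for some constant $C$,
\begin{equation}
\sum_\pi\max\left(\Wc_\pi(z)-CK\Lambda,0\right)^2\ll T^{1+\eta}HK. \label{eq:variance}
\end{equation}

Write $m_\pi(K)=\sum_{\varphi\in\Bc_\pi}m_\varphi(z;K)$. Proposition~\ref{prop:weights} and \eqref{eq:sobolev} show that for some constant $c>0$,
\begin{equation}
\Wc_\pi(z)\geq c\,m_\pi(K)-O\left(T^{-\eta}m_\pi(K\Lambda)+1\right). \label{eq:lower}
\end{equation}
In order to absorb the error term, we use the values $K_i=\tau^{1/2}T^\eta\Lambda^i$ with $0\leq i\leq I$, all of which satisfy \eqref{eq:range}. Suppose that $m_\pi(K_0)\geq\tau^{1/2}T^{3\eta}$. Then there is an $i<I$ with
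\[m_\pi(K_{i+1})\leq T^{\frac\eta2}m_\pi(K_i),\]
for otherwise $m_\pi(K_I)\geq T^{10}$, contrary to \eqref{eq:sobolev}. For $K=K_i$, we deduce from \eqref{eq:lower} that $\Wc_\pi(z)-CK\Lambda\geq\frac c2m_\pi(K_0)$. Summing \eqref{eq:variance} over the $O(1)$ values of $i$, we arrive at
\begin{equation}
\sum_{\pi\colon m_\pi(K_0)\geq\tau^{1/2}T^{3\eta}}m_\pi(K_0)^2\ll T^{1+3\eta}H\tau^{\frac12}. \label{eq:final}
\end{equation}

Now take $\eta=\epsilon/10$. Since $K_0\geq\tau^{1/2}$, the theorem follows for $H$ as in \eqref{eq:range}. If $T^{1/3}\leq H<T^{1/3+2\eta}$, we apply \eqref{eq:final} to the window of length $T^{1/3+2\eta}$. If $H>T^{1-6\eta}$, we apply it to $O(T^{6\eta})$ windows $[T',T'+(T')^{1-6\eta}]$ with $T\leq T'\leq2T$. In both cases, the new value of $K_0$ is at least $(T/H)^{1/2}$, and the threshold and the total bound exceed $(T/H)^{1/2}$ and $T^{3/2}H^{1/2}$ by factors $O(T^{9\eta})$.
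\end{proof}

\subsection{Proof of Proposition~\ref{prop:weights}}

Let $\tau\leq s\leq\tau+1$. In the integral defining $\widehat\Phi(s;r,k)$, the function \eqref{eq:Phi} is evaluated at
\[t+ia=se^{i\phi}\cosh\frac\rho2,\qquad|b|=s\sinh\frac\rho2.\]
In the variables $t'=t-\tau$ and $a'=a/A$, we have $\partial_\phi=(\tau+t')A^{-1}\partial_{a'}-Aa'\partial_{t'}$. Since $1\leq A\leq K=\tau/A$, the $j$-th derivative in $\phi$ of the first two factors of $\Phi$ is $O_j(K^j)$. As $|P_k|\leq1$, integration by parts gives $\widehat\Phi(s;r,k)\ll_j(K/|k|)^j$, which proves the second claim.

Now let $|k|\leq K\Lambda$. Up to a negligible error, we may restrict to $\rho\leq\Lambda/H$ and $|\phi|\leq\Lambda/K$. Put $E=\Lambda^4T^{-2\eta}$. By \eqref{eq:range}, each of $\tau/K^2$, $1/\tau$, $T/H^3$, and $K^2/H^2$ is at most $T^{-2\eta}$. In the restricted region, Taylor expansion and Lemma~\ref{lm:legendre} therefore yield
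\begin{gather*}
t=s+O(E),\qquad\frac{a^2}{A^2}=K^2\phi^2+O(E),\qquad\frac{|b|^2}{B^2}=\frac{H^2\rho^2}4+O(E),\\
J_0(2H|b|)=J_0(Hs\rho)+O\left(\frac E{\sqrt{T\rho}}\right),\qquad P_k(\rho;r)=J_0(r\rho)+O\left(\frac E{\sqrt{T\rho}}\right),
\end{gather*}
as well as $\sinh\rho=\rho(1+O(E))$. Both Bessel functions are $O((T\rho)^{-1/2})$, so these approximations cause a total error of
\[O\left(E\cdot\frac\Lambda K\cdot\frac\Lambda{TH}\right)=O\left(\frac{T^{-\eta}}{KTH}\right).\]
After extending the ranges of integration again, the main term is
\[e^{-\pi(s-\tau)^2}\int_{-\infty}^\infty e^{-\pi K^2\phi^2+2ik\phi}\,d\phi\int_0^\infty e^{-\pi H^2\rho^2/4}J_0(Hs\rho)J_0(r\rho)\rho\,d\rho.\]
The first integral equals $K^{-1}e^{-k^2/(\pi K^2)}$. By \eqref{eq:weber}, the second equals
\[\frac2{\pi H^2}\exp\left(-\frac{H^2s^2+r^2}{\pi H^2}\right)I_0\left(\frac{2sr}{\pi H}\right)\asymp\frac1{H^2\tau}\exp\left(-\frac{(Hs-r)^2}{\pi H^2}\right)\asymp\frac1{TH},\]
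because $Hs$ and $r$ both lie in $[T,T+H]$. Integrating over $s$ completes the proof.\qed

\section{Proof of Proposition~\ref{prop:norm}}

Let $\Oc^0$ be the set of traceless elements of $\Oc$. For $h\in G$ with $hi\in\Omega$, we consider the lattice
\[\Lc=\frac1{2q}h^{-1}\Oc^0h\]
in the space of traceless matrices $Q=(a,b)$. These lattices form a compact family, so there is a constant $c_0\in(0,1)$ such that every nonzero $Q\in\Lc$ has Euclidean length $|Q|\geq2c_0$. The form $\langle\cdot,\cdot\rangle$ is rational on $\Lc$, with bounded denominators.

\subsection{A counting lemma}

Let $\Cc(M,R)$ denote the cylinder $|a|\leq M$, $|b|\leq R$. It contains $O((1+M)(1+R)^2)$ points of $\Lc$. The following count is essentially no larger than this bound for its diagonal terms.

\begin{lemma}\label{lm:count}
Let $1\leq\Delta\leq M$ and $R\geq1$. The number of pairs $Q_1,Q_2\in\Lc\cap\Cc(M,R)$ with $\det Q_1=\det Q_2$ and $\big||a_1|-|a_2|\big|\leq\Delta$ is $O(\Delta^3MR^2\log2R)$.
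\end{lemma}
\begin{proof}
Replacing $Q_2$ by $-Q_2$ if necessary, we may assume that $|a_1-a_2|\leq\Delta$. The vectors $S_1=Q_1-Q_2$ and $S_2=Q_1+Q_2$ satisfy $\langle S_1,S_2\rangle=0$. After doubling $M$ and $R$, it thus suffices to count orthogonal pairs of lattice vectors $S_1\in\Cc(\Delta,R)$ and $S_2\in\Cc(M,R)$.

Call a nonzero vector $S=(a,b)\in\Lc$ \emph{flat} if $|a|\leq|b|$. Flat vectors have $|b|\geq c_0$, so that for $M'\geq1$ and $R'>0$,
\begin{equation}
\sum_{S\in\Cc(M',R')\text{ flat}}1\ll M'R'^2,\qquad\sum_{S\in\Cc(M',R')\text{ flat}}\frac1{|S|}\ll M'R'. \label{eq:flat}
\end{equation}
Let $S$ be flat and primitive. The lattice $\Lc\cap S^\perp$ has rank two and covolume $\asymp|S|$. The plane $S^\perp$ is a graph of bounded slope over a plane containing the $a$-axis, so it meets $\Cc(M',R')$ in a symmetric convex set of area $O(M'R')$. Either the lattice points in this set are collinear, or their number is bounded by a constant times the area divided by the covolume. Hence for all $M',R'>0$,
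\begin{equation}
\sharp\{S'\in\Lc\cap S^\perp\cap\Cc(M',R')\text{ primitive}\}\ll1+\frac{M'R'}{|S|}. \label{eq:plane}
\end{equation}

There are $O(\Delta^3)$ vectors $S_1$ that are not flat. The pairs involving these, and the pairs with $S_2=0$, contribute $O(\Delta^3MR^2)$. For the other pairs, write $S_i=g_iS_i'$ with $g_i\in\mathbb{N}$ and $S_i'$ primitive.

If $g_2\leq g_1M/c_0$, we choose $S_1'$ first. By \eqref{eq:plane} and \eqref{eq:flat}, the number of such pairs is
\[\ll\sum_{g_1\ll R}\ \sum_{g_2\ll g_1M}\ \sum_{\substack{S_1'\in\Cc(\Delta,R/g_1)\\ \text{flat}}}\left(1+\frac{MR}{g_2^2|S_1'|}\right)\ll\sum_{g_1\ll R}\frac{\Delta MR^2}{g_1}.\]
If $g_2>g_1M/c_0$, then $S_2'$ has $|a|<c_0$ and is therefore flat. We choose it first, and the number of such pairs is
\[\ll\sum_{g_2\ll R}\ \sum_{g_1\leq g_2}\ \sum_{\substack{S_2'\in\Cc(1,R/g_2)\\ \text{flat}}}\left(1+\frac{\Delta R}{g_1^2|S_2'|}\right)\ll\sum_{g_2\ll R}\frac{\Delta R^2}{g_2}.\qedhere\]
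\end{proof}

\subsection{Separation of the trace}

We take $\epsilon$ to be small compared with $\eta$ and write $\nu=H/(2\pi)$. We use the coordinates $g=\mathsf{n}(x)\mathsf{d}(y)\mathsf{w}\mathsf{n}(u)$ with $y>0$, which cover almost all of $G/\{\pm1\}$. In them, the Haar measure is a multiple of $y^{-3}\,dx\,dy\,du$, and $\Im(gi)=y^2/(1+u^2)$. Moreover,
\[\omega(g)\Phi(X)=y^2e(x\det X)\Psi_u(yX),\qquad\Psi_u=\omega(\mathsf{w}\mathsf{n}(u))\Phi.\]
Put $p_1=A^{-2}-2iu$ and $p_2=B^{-2}+2iu$. Two Gaussian integrals and \eqref{eq:weber} show that $\Psi_u(t,a,b)=4\psi_0(t)\psi_1(a)\psi_2(|b|)$, where
\begin{align}
|\psi_0(t)|&=(1+4u^2)^{-\frac14}\exp\left(-\frac{4\pi(t-u\tau)^2}{1+4u^2}\right), \label{eq:psi0}\\
\psi_1(a)&=p_1^{-\frac12}\exp\left(-\frac{4\pi a^2}{p_1}\right), \notag\\
\psi_2(\beta)&=p_2^{-1}\exp\left(-\frac{4\pi(\beta^2+\nu^2)}{p_2}\right)I_0\left(\frac{8\pi\nu\beta}{p_2}\right). \notag
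\end{align}
We note that
\begin{equation}
\Re(1/p_1)=(A|p_1|)^{-2},\qquad\Re(1/p_2)=(B|p_2|)^{-2}. \label{eq:real}
\end{equation}

The quotient $\Gamma_0(q)\backslash G$ is covered by finitely many $\SL_2(\Z)$-translates of the standard Siegel set. On each of them, we use \eqref{eq:cusps}. Every $\gamma\in q^{-1}\Oc$ is the sum of a scalar $t\in\frac1{2q}\Z$ and an element of $\frac1{2q}\Oc^0$. The scalar $\gamma$ contribute equally for $\Phi^z$ and $\Phi^w$, so they cancel in $\theta_F$.

Let $\theta^*(g)$ be the sum of the nonscalar terms for one of $\Phi^z$ and $\Phi^w$. Each Schwartz seminorm of $\omega(\kappa)\Phi$ is $T^{O(1)}$, uniformly for $\kappa\in\mathrm{SO}(2)$. As the term $\gamma=0$ is absent, the Iwasawa decomposition shows that $\theta^*(g)\ll T^{O(1)}$ whenever $\Im(gi)\geq\frac14$. In particular, $\theta_F$ is bounded.

On the Siegel set, we have $y\geq(1+|u|)/2$, and $x$ lies in an interval of length one depending on $y$ and $u$. The part with $y>T^C$ has measure $O(T^{-C})$, so we may discard it for a large constant $C$. Since $\Psi_{-u}(X)=\overline{\Psi_u(-X)}$, it suffices to treat $u>0$.

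The coefficient $c_\sigma(\gamma)$ depends on $t$ only modulo $1$. On each of the $2q$ residue classes, the sum $\theta^*$ is therefore the product of a sum over $t$ and a sum over $Q\in\Lc\setminus\{0\}$. We bound the former by
\begin{equation}
\vartheta(y,u)=\sum_{t\in\frac1{2q}\Z}|\psi_0(yt)|\ll(1+u)^{-\frac12}, \label{eq:unary}
\end{equation}
where we have used \eqref{eq:psi0} and $y\gg1+u$. We then extend the $x$-integral to a full period and apply Parseval's identity. It remains to prove that for all bounded coefficients $c(Q)$,
\begin{equation}
\iint\limits_{\substack{u>0\\ (1+u)/2\leq y\leq T^C}}\vartheta(y,u)^2\sum_D\Bigg|\sum_{\substack{0\neq Q\in\Lc\\ \det Q=D}}c(Q)\psi_1(ya)\psi_2(y|b|)\Bigg|^2y\,dy\,du\ll T^{O(\epsilon)}\frac{AB}\nu. \label{eq:goal}
\end{equation}
We treat the vectors with $|b|\leq c_0$ and those with $|b|>c_0$ separately.

\subsection{Vectors close to the axis}

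A nonzero $Q\in\Lc$ with $|b|\leq c_0$ has $|a|\geq c_0$. There are $O(1)$ such vectors with $a$ in any unit interval, and hence $O(1)$ of any given determinant. By the Cauchy--Schwarz inequality, their contribution to \eqref{eq:goal} is
\begin{equation}
\ll\iint\vartheta(y,u)^2\sum_{\substack{Q\neq0\\|b|\leq c_0}}|\psi_1(ya)\psi_2(y|b|)|^2\,y\,dy\,du. \label{eq:near}
\end{equation}
Using \eqref{eq:real} and comparing with an integral, we see that the sum of $|\psi_1(ya)|^2$ over these $Q$ is $O(A/y)$. It is negligible if $y>T^\epsilon A|p_1|$. The bound $I_0(\zeta)\ll e^{\Re(\zeta)}(1+|\zeta|)^{-1/2}$ for $\Re(\zeta)\geq0$ gives
\begin{equation}
|\psi_2(\beta)|^2\ll\frac1{|p_2|^2+\nu\beta|p_2|}\exp\left(-\frac{8\pi(\beta-\nu)^2}{(B|p_2|)^2}\right). \label{eq:psi2}
\end{equation}

If $u\leq1$, we may thus assume that $y\ll T^\epsilon A$. By \eqref{eq:sizes}, we then have $y|b|\leq\nu/2$ and $B|p_2|\ll\nu T^{-\eta}$, so that \eqref{eq:psi2} is negligible.

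Now let $u\geq1$. Distinguishing the cases $\beta\geq\nu/2$ and $\beta<\nu/2$ in \eqref{eq:psi2}, we find that
\[\sup_{\beta\geq0}|\psi_2(\beta)|^2\ll\frac1{u\nu^2}+\min\left(\frac1{u^2},\frac{B^2}{\nu^2}\right).\]
For $Y\leq y\leq2Y$, the terms of $\vartheta(y,u)$ are negligible unless $t\asymp u\tau/Y$. Hence by \eqref{eq:psi0} and \eqref{eq:unary}, up to a negligible error,
\[\int_Y^{2Y}\vartheta(y,u)^2\,dy\ll u^{-\frac12}\sum_{t\asymp u\tau/Y}\frac{u^{1/2}}t\ll1.\]
Since $B\nu\asymp\tau\geq1$, we conclude that \eqref{eq:near} is
\[\ll A\log T\int_1^{2T^C}\left(\frac1{u\nu^2}+\min\left(\frac1{u^2},\frac{B^2}{\nu^2}\right)\right)du\ll\frac{AB}\nu(\log T)^2.\]

\subsection{Vectors away from the axis}

For the vectors with $|b|>c_0$, we use only that $\vartheta(y,u)\ll1$, and we exploit oscillation in $u$. In the quadrant $-\frac\pi2\leq\arg\zeta\leq0$, the identity $\pi iI_0(\zeta)=K_0(\zeta)-K_0(e^{\pi i}\zeta)$ and the standard estimates for the $K$-Bessel function give
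\[I_0(\zeta)=\sum_\pm e^{\pm\zeta}\mathcal{K}_\pm(\zeta),\qquad\mathcal{K}_\pm^{(j)}(\zeta)\ll_j|\zeta|^{-\frac12-j}\quad\text{for all }\zeta\neq0.\]
Accordingly, $\psi_1(ya)\psi_2(y|b|)$ is the sum over both signs of
\[f_Q(y,u)=p_1^{-\frac12}p_2^{-1}\exp\left(-\frac{4\pi y^2a^2}{p_1}-\frac{4\pi(y|b|\mp\nu)^2}{p_2}\right)\mathcal{K}_\pm\left(\frac{8\pi\nu y|b|}{p_2}\right).\]

Vectors of length exceeding a large power of $T$ contribute negligibly. At the cost of a power of $\log T$, we may therefore fix the sign and restrict to
\[R<|b|\leq2R,\qquad Y\leq y\leq2Y,\qquad u\in\mathcal{U}.\]
Here $R\geq c_0$, and either $\mathcal{U}=[U,2U]$ with $U\geq A^{-2}$, or $\mathcal{U}=[0,U]$ with $U=A^{-2}$. In both cases, $Y\gg1+U$. In the first case, positivity allows us to replace the indicator function of $\mathcal{U}$ by $W(u/U)$, where $W$ is a fixed smooth majorant supported in $[\frac12,3]$.

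Put $V=B^{-2}+U$. Since $B\leq A$, we have $|p_1|\asymp U$ and $|p_2|\asymp V$ throughout, so that
\begin{equation}
f_Q(y,u)\ll(UV\nu YR)^{-\frac12}. \label{eq:size}
\end{equation}
By \eqref{eq:real}, the term $f_Q(y,u)$ is negligible unless
\begin{equation}
|a|\leq T^\epsilon\frac{AU}Y\ll T^\epsilon A,\qquad\big|y|b|\mp\nu\big|\leq T^\epsilon BV. \label{eq:support}
\end{equation}
We open the square in \eqref{eq:goal}, and we consider $y$ and a pair $Q_1,Q_2$ of equal determinant $D$ for which \eqref{eq:support} holds.

\begin{lemma}\label{lm:osc}
The $u$-integral of $f_{Q_1}\overline{f_{Q_2}}$ is negligible unless $a_1^2-a_2^2\ll T^{4\epsilon}$.
\end{lemma}
\begin{proof}
If $\mathcal{U}=[0,A^{-2}]$, then \eqref{eq:support} already gives $a_1,a_2\ll T^\epsilon$. So let $u\asymp U\geq A^{-2}$. For $j\geq0$, we have that
\[\frac{d^j}{du^j}\left(\frac1{p_1}-\frac i{2u}\right)\ll_j\frac1{A^2U^{2+j}},\]
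and similarly
\[\frac{d^j}{du^j}\frac1{p_2}\ll_j\frac{B^2}{U^j}\quad\text{if }U\leq B^{-2},\qquad\frac{d^j}{du^j}\left(\frac1{p_2}+\frac i{2u}\right)\ll_j\frac1{B^2U^{2+j}}\quad\text{if }U>B^{-2}.\]
In view of \eqref{eq:support}, it follows that $f_Q=e(\Xi_Q/u)\widetilde f_Q$, where
\[\Xi_Q=\begin{dcases*}-y^2a^2&if $U\leq B^{-2}$,\\-y^2a^2+(y|b|\mp\nu)^2=\nu^2-y^2D\mp2\nu y|b|&if $U>B^{-2}$,\end{dcases*}\]
and where $\partial_u^j\widetilde f_Q$ is bounded by $O_j((T^{2\epsilon}/U)^j)$ times the right hand side of \eqref{eq:size}. Repeated integration by parts shows that the integral is negligible unless $|\Xi_{Q_1}-\Xi_{Q_2}|\leq T^{3\epsilon}U$.

If $U\leq B^{-2}$, this condition gives $a_1^2-a_2^2\ll T^{3\epsilon}U/Y^2\ll T^{3\epsilon}$. If $U>B^{-2}$, then \eqref{eq:support} gives $R\ll T^\epsilon(\nu+BU)/Y$, and so
\[a_1^2-a_2^2=|b_1|^2-|b_2|^2\ll\frac{T^{3\epsilon}UR}{\nu Y}\ll T^{4\epsilon}\left(\frac U{Y^2}+\frac B\nu\cdot\frac{U^2}{Y^2}\right)\ll T^{4\epsilon},\]
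because $Y\gg1+U$ and $B\ll\nu$.
\end{proof}

The surviving pairs satisfy $|a_1|-|a_2|\ll T^{2\epsilon}$. By Lemma~\ref{lm:count} with $\Delta\asymp T^{2\epsilon}$ and $M=\Delta A$, there are $O(T^{9\epsilon}AR^2)$ of them. For each pair, the second condition in \eqref{eq:support} confines $y$ to an interval of length $O(T^\epsilon BV/R)$. By \eqref{eq:size}, one pair therefore contributes
\[\ll U\cdot Y\cdot\frac{T^\epsilon BV}R\cdot\frac1{UV\nu YR}=\frac{T^\epsilon B}{\nu R^2}\]
to \eqref{eq:goal}. The total is $O(T^{10\epsilon}AB/\nu)$. This proves \eqref{eq:goal}, and with it Proposition~\ref{prop:norm}.\qed

\end{document}
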